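\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Integers represented by polynomials in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\in\ZZ[x,y]$ have degree $n\geq 3$ and a leading form of non-zero discriminant. We give an asymptotic formula, with a power saving, for the number of integers in $[-X,X]$ represented by $f$. This removes the homogeneity assumption from the theorem of Stewart and Xiao. The main step is to show that $f(x,y)=f(u,v)$ has few non-trivial solutions. For cubic $f$, the proof adjoins an integral coordinate that raises the degree of this threefold from three to four.
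\end{abstract}

\maketitle

\section{Introduction}
Fix a polynomial $f\in\ZZ[x,y]$ of degree $n\geq 3$, and assume that its homogeneous part $F$ of degree $n$ has non-zero discriminant. There are exactly $n$ complex lines on which $f$ restricts to a polynomial of degree at most $n-2$. We call them the \emph{asymptotes} of $f$, and study
\[R_f(X)\coloneqq\#\{m\in\ZZ: |m|\leq X,\ m=f(P)\text{ for some }P\in\ZZ^2\text{ on no asymptote}\}.\]

Let $A_F$ be the area of $\{P\in\RR^2:|F(P)|\leq 1\}$, which is finite. Let $G$ be the group of affine transformations $\gamma$ of $\QQ^2$ with $f\circ\gamma=f$. It contains no non-zero translation, so it embeds in the finite group of automorphisms of $F$. If $M$ is a common denominator for the coefficients of all $\gamma\in G$, define
\begin{equation}\label{eq:W}
\mu(P)\coloneqq\#\{\gamma\in G:\gamma P\in\ZZ^2\},\qquad
W_f\coloneqq\frac1{M^2}\sum_{P\in(\ZZ/M\ZZ)^2}\frac1{\mu(P)}.
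\end{equation}
Throughout, $\delta=\frac1{55}$ if $n=3$ and $\delta=\frac1{20}$ if $n\geq 4$.

\begin{theorem}\label{theorem:values}
For every $\epsilon>0$, we have
\[R_f(X)=W_fA_FX^{\frac2n}+O_{f,\epsilon}\left(X^{\frac{2-\delta}{n-\delta}+\epsilon}\right).\]
\end{theorem}

The problem has a long history when $f=F$ is a form. Erd\H{o}s and Mahler~\cite{EM} obtained the lower bound $\gg X^{2/n}$ for irreducible forms in 1938. Hooley~\cite{Hooley} found the asymptotic formula for irreducible cubic forms of non-square discriminant, and Stewart and Xiao~\cite{SX}, building on work of Heath-Brown~\cite{HB} and Salberger, found it for all forms of non-zero discriminant. Their error term is smaller than ours, but their argument counts rational points on a projective surface and so needs homogeneity.

For inhomogeneous $f$, the asymptotic results that we know of concern polynomials with separated variables. The case $p(x)+p(y)$, with $x,y$ positive, was settled by Wooley~\cite{Wooley} for $n=3$, by Browning~\cite{Br05} for $n\geq7$, by Browning and Heath-Brown~\cite{BHB} for $n\geq5$, and by Browning~\cite{Br15} for $n=4$. Wooley also treated differences of two values of a cubic. Theorem~\ref{theorem:values} allows arbitrary lower order terms, and $F$ may be indefinite or reducible.

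We deduce Theorem~\ref{theorem:values} from two results. The first counts points rather than values. Call $P\in\ZZ^2$ \emph{exceptional} if it lies on an asymptote, or if $f$ takes the value $f(P)$ infinitely often on $\ZZ^2$. We will see that there are only finitely many such values.

\begin{theorem}\label{theorem:points}
Fix a positive integer $q$ and $P_0\in\ZZ^2$. The number of non-exceptional $P\equiv P_0\bmod q$ with $|f(P)|\leq X$ is
\[q^{-2}A_FX^{\frac2n}+O_{f,q,\epsilon}\left(X^{\frac1{n-1}+\epsilon}\right).\]
\end{theorem}

For forms this goes back to Mahler~\cite{Mahler}. The extension is short once one uses the Subspace Theorem in the manner of Corvaja and Zannier~\cite{CZ}. Most of our work goes into the second result. We write $|\cdot|$ for the maximum norm.

\begin{theorem}\label{theorem:paucity}
The number of pairs $P,Q\in\ZZ^2$ with $|P|,|Q|\leq B$, such that $f(P)=f(Q)$, $Q\notin G\cdot P$, and $P$ is on no asymptote, is $O_f(B^{2-\delta})$.
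\end{theorem}

If one fixes a variable and applies the determinant method to the resulting surfaces, the natural exponent is $1+2/\sqrt n$, which is less than $2$ only for $n\geq5$. We work on the threefold $f(P)=f(Q)$ itself. Proposition~\ref{prop:cover} gives access to the exponent $3/n^{1/3}$, which is less than $2$ for $n\geq4$. When $n=3$, the equation forces a divisibility. Dividing out produces a fifth integer, not much larger than $B$, and places the solution on a threefold of degree four.

We do not use the recently announced proof of Vojta's conjecture~\cite{OAI}. In the two hardest cases $n=3,4$, the threefold is not of log general type, so that conjecture does not predict that its integral points are degenerate.

The exclusions above are necessary. The polynomial $x(x^2+y^2)+y$ represents every integer on its asymptote $x=0$, and $x(x^2-2y^2-1)$ vanishes at infinitely many integral points off its asymptotes. It is easy to restore the omitted values. Let $L_f(X)$ count the integers in $[-X,X]$ that are values of $f$ at integral points of the asymptotes. These are the values of at most $n$ polynomials in one variable, and $L_f(X)\leq n$ if $F$ has no linear factor over $\QQ$.

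\begin{corollary}\label{cor:all}
Suppose that $f$ does not have degree exactly $1$ on any asymptote with infinitely many integral points. Then
\[\#\big(f(\ZZ^2)\cap[-X,X]\big)=W_fA_FX^{\frac2n}+L_f(X)+O_{f,\epsilon}\left(X^{\frac{2-\delta}{n-\delta}+\epsilon}\right).\]
\end{corollary}

In the remaining case $f$ represents a full arithmetic progression, and the count is $L_f(X)+O_f(X^{2/n})$ by Theorem~\ref{theorem:values}.

From now on implied constants may depend on the fixed polynomial and on $\epsilon$. Those in Section~\ref{section:thue} are in general ineffective. Varieties and irreducibility are taken over $\mathbb{C}$.

\section{Heuristics}
This section is not used in the proofs. The region $|f|\leq X$ has area close to $A_FX^{2/n}$, and a typical integral point $P$ shares its value with the $\mu(P)$ integral points of its $G$-orbit. If there were no other coincidences, we would get the constant $W_fA_F$.

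As $P$ and $Q$ range over a box of side $B$, the difference $f(P)-f(Q)$ ranges over an interval of length about $B^n$. This suggests about $B^{4-n}$ accidental coincidences. Parametric solutions can add $\gg B$ more, as the solutions $(t,12t)$ and $(9t,10t)$ do for $x^3+y^3$. We therefore expect Theorem~\ref{theorem:paucity} to hold with $B^{1+\epsilon}$, and we have not tried to optimise $\delta$.

\section{Inhomogeneous Thue inequalities}\label{section:thue}
\subsection{Branches at infinity}
After a change of variables in $\mathrm{GL}_2(\ZZ)$, we may assume that $F=c\prod_j(y-\alpha_jx)$, with $c\neq0$ and the $\alpha_j$ distinct. Apply the implicit function theorem to $u^nf(1/u,z/u)$ at $(0,\alpha_j)$. We obtain convergent power series $z_j(u)$ over $\QQ(\alpha_j)$ such that, for large $|x|$,
\[f(x,y)=c\prod_j(y-\phi_j(x)),\qquad \phi_j(x)\coloneqq xz_j(1/x)=\alpha_jx+\beta_j+O(|x|^{-1}).\]
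The asymptotes are the lines $y=\alpha_jx+\beta_j$.

Let $C_0$ be a large constant and let $X\geq 1$. Suppose that $P=(x,y)\in\RR^2$ satisfies $|f(P)|\leq X$ and $|P|\geq C_0X^{1/n}$. Then $|F(P)|/|P|^n$ is small, so $y/x$ is close to a real $\alpha_j$. The other factors of $f$ are $\gg|x|$, and hence
\begin{equation}\label{eq:branch}
|x|\asymp|P|,\qquad |y-\phi_j(x)|\ll X|x|^{1-n}.
\end{equation}

\begin{lemma}\label{lemma:area}
The region $|f|\leq X$ has area $A_FX^{2/n}+O(X^{1/n})$. For $B\geq C_0X^{1/n}$, the part with $|P|>B$ has area $O(XB^{2-n})$.
\end{lemma}
\begin{proof}
The second claim follows by integrating~\eqref{eq:branch}. For the first, put $\eta=X^{-1/n}$, $f_\eta(P)=\eta^nf(P/\eta)$ and $f_0=F$. We must show that the areas of $|f_\eta|\leq1$ and $|F|\leq1$ differ by $O(\eta)$. Fix a large constant $R$.

Where $|x|\leq R$, both regions are bounded and $f_\eta=F+O(\eta)$ on them. There the symmetric difference lies in a set $|F|=1+O(\eta)$, which has area $O(\eta)$ by homogeneity.

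For fixed $x$ with $|x|>R$, the set of $y$ with $|f_\eta(x,y)|\leq1$ has measure
\[|x|^{1-n}\int_{-1}^1\sum_{\substack{z\in\RR\\ p_{\eta,t}(z)=0}}\frac{dt}{|p_{\eta,t}'(z)|},\qquad p_{\eta,t}(z)\coloneqq x^{-n}\big(f_\eta(x,xz)-t\big).\]
The coefficients of $p_{\eta,t}$ are within $O(1/R)$ of those of $F(1,z)$, and within $O(\eta/|x|)$ of those of $p_{0,t}$. So it has one simple root near each $\alpha_j$, which is real exactly when $\alpha_j$ is. Replacing $\eta$ by $0$ changes each root, and the derivative there, by $O(\eta/|x|)$. The measure changes by $O(\eta|x|^{-n})$, and we integrate over $x$.
\end{proof}

\subsection{Large solutions}
Schmidt's Subspace Theorem~\cite{Schmidt} states that, for linearly independent linear forms $L_1,\dots,L_m$ in $m$ variables with algebraic coefficients and for $\kappa>0$, the non-zero $\mathbf v\in\ZZ^m$ with $\prod_i|L_i(\mathbf v)|<|\mathbf v|^{-\kappa}$ lie in finitely many proper subspaces. The next lemma follows the method of~\cite{CZ}.

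\begin{lemma}\label{lemma:height}
Only finitely many integers are represented infinitely often by $f$. There is a constant $C$ such that $|P|\ll(1+|f(P)|)^C$ for every non-exceptional $P$.
\end{lemma}
\begin{proof}
It suffices to consider large $P\in\ZZ^2$ with $|f(P)|\leq|P|^{1/2}$. We first show that these lie on finitely many curves. By~\eqref{eq:branch}, for some $j$, which we fix,
\[u\coloneqq\frac1x,\qquad v\coloneqq\frac yx-z_j(u)\quad\text{ satisfy }\quad |v|\ll|u|^{\frac52}.\]
The polynomials $g$ of degree at most $d$ over $\QQ(\alpha_j)$ form a space of dimension $m=\binom{d+2}2$. For $g\neq0$, the function $x^{-d}g(x,y)$ is a non-zero convergent power series in $u$ and $v$. Give $u^av^b$ the weight $a+\frac52b$, and order the monomials by weight, breaking ties arbitrarily. By elimination there is a basis $g_1,\dots,g_m$ whose series have distinct initial monomials, of weights $\nu_1,\dots,\nu_m$. Then $|g_i(P)|\ll|x|^{d-\nu_i}$.

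There are $(\frac15+o(1))w^2$ monomials of weight at most $w$. Therefore, as $d\to\infty$,
\[\sum_i\nu_i\geq\left(\tfrac23\sqrt{\tfrac52}+o(1)\right)dm.\]
Since $\frac23\sqrt{5/2}>1$, we can fix $d$ so that $\prod_i|g_i(P)|\ll|x|^{-1}$. The $g_i(P)$ are independent linear forms in the vector $(x^ay^b)_{a+b\leq d}$, whose norm is $\asymp|x|^d$. The Subspace Theorem now puts $P$ on one of finitely many irreducible curves.

The curves on which $f$ is constant account for finitely many values. Each of these values is either taken finitely often, or taken only at exceptional points. On any other curve, consider a neighbourhood of a place at infinity. If $f$ is bounded there, it takes finitely many integer values, so the neighbourhood has finitely many integral points. Otherwise $f$ has a pole, and $|f(P)|\gg|P|^{\kappa}$ there for some $\kappa>0$. Both claims follow.
\end{proof}

\begin{lemma}\label{lemma:tail}
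For $B\geq C_0X^{1/n}$, the number of non-exceptional $P$ with $|f(P)|\leq X$ and $|P|>B$ is $\ll X^\epsilon(1+XB^{2-n})$.
\end{lemma}
\begin{proof}
Consider a dyadic range $T<|P|\leq2T$ with $T\geq B$. By Lemma~\ref{lemma:height} we may assume $T\ll X^C$. By~\eqref{eq:branch}, for some real $\alpha_j$,
\[|y-\alpha_jx-\beta_j|\ll\omega\coloneqq T^{-1}+XT^{1-n}.\]
If $\omega\gg1$, there are $O(T\omega)$ such points. Suppose that $\omega$ is less than a small constant. If $\alpha_j$ is rational, then so is $\beta_j$, and $P$ must lie on the asymptote. If $\alpha_j$ is irrational, two such points differ by a vector $(a,b)$ with $a\neq0$ and $|b-\alpha_ja|\ll\omega$. Roth's theorem gives $|a|\gg\omega^{-1+\epsilon}$, so there are $O(1+T\omega^{1-\epsilon})$ points.

As $\omega\geq T^{-1}$, the count is always $\ll T^\epsilon(1+XT^{2-n})$. Sum over $T$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:points}}
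Take $B=C_0X^{1/(n-1)}$. The region $|f(P)|\leq X$, $|P|\leq B$ meets each horizontal or vertical line in $O(1)$ intervals. By Davenport's lemma~\cite{Davenport}, the number of its points in a residue class modulo $q$ is $q^{-2}$ times its area, plus $O(B)$. The exceptional points lie on a fixed curve, so only $O(B)$ of them are counted. Now apply Lemma~\ref{lemma:area} and Lemma~\ref{lemma:tail}, noting that $XB^{2-n}\ll B$.\qed

\section{Covering by varieties of small degree}
We begin with a version of Heath-Brown's $p$-adic determinant method~\cite{HB}, which developed from that of Bombieri and Pila~\cite{BP}.

\begin{lemma}\label{lemma:det}
Fix $N\geq1$ and $0<\theta<1$. There is an integer $D$ such that the following holds for all $B$ large in terms of $N$ and $\theta$. Let $Y\subset\Aff^N$ be irreducible of dimension $j\geq1$ and degree greater than $\theta^{-j}$. Let $\mathbf a\in Y\cap\ZZ^N$, and let $q\geq B^\theta$ be squarefree. Suppose that there are $N-j$ integer polynomials vanishing on $Y$, whose Jacobian matrix at $\mathbf a$ has a maximal minor coprime to $q$.

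Then some polynomial of degree at most $D$, not identically zero on $Y$, vanishes at every $\mathbf x\in Y\cap\ZZ^N$ with $|\mathbf x|\leq B$ and $\mathbf x\equiv\mathbf a\bmod q$.
\end{lemma}
\begin{proof}
Let $e$ be the least integer greater than $\theta^{-j}$. General linear forms $t_0,\dots,t_j$ map $Y$ onto a hypersurface whose equation has degree $\deg Y\geq e$ in $t_0$. So the monomials $t_0^{b_0}\cdots t_j^{b_j}$ with $b_0<e$ are linearly independent on $Y$. The number of them of degree at most $m$ is $H(m)=em^j/j!+O(m^{j-1})$. Extending a linearly independent set one degree at a time, we find $R=H(D)$ monomials in the original coordinates, independent on $Y$, with at least $H(m)$ of degree at most $m$ for each $m\leq D$. Their degrees have sum at most
\[E_1=\left(\tfrac j{j+1}+o(1)\right)RD\qquad(D\to\infty).\]
Evaluating these monomials at any $R$ of the points gives an integer determinant $\Delta$ with $|\Delta|\leq R!\,B^{E_1}$.

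Let $p\mid q$. By the implicit function theorem over $\ZZ_p$, the coordinates of our points are given by fixed power series over $\ZZ_p$ in $j$ of the differences $x_i-a_i$. These differences are divisible by $p$. By multilinearity, $\Delta$ is a convergent $\ZZ_p$-linear combination of determinants formed from $R$ distinct monomials in them. Thus $q^{E_2}\mid\Delta$, where $E_2$ is the least sum of degrees of $R$ distinct monomials in $j$ variables. We have
\[E_2=\left(\tfrac j{j+1}+o(1)\right)R(j!R)^{\frac1j}=\left(\tfrac j{j+1}+o(1)\right)RDe^{\frac1j}.\]
Since $\theta e^{1/j}>1$, we can fix $D$ with $\theta E_2>E_1$ for every $j\leq N$. Then every such $\Delta$ vanishes for large $B$. Hence a non-trivial combination of the $R$ monomials vanishes at all the points.
\end{proof}

We would like to apply Lemma~\ref{lemma:det} again to the subvarieties it produces, with the same modulus. The obstacle is that they may be singular modulo $q$. For surfaces this is overcome in Salberger's global determinant method~\cite{Salberger}, by comparing the auxiliary varieties attached to different moduli (see also~\cite{HB09}). We use the same idea, with Ramsey's theorem to organise the comparison in any dimension.

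\begin{proposition}\label{prop:cover}
Fix positive $N,D_0,r,c,\epsilon$ and $0<\theta<1$. Let $\cS\subset\ZZ^N\cap[-B,B]^N$ meet at most $cp^r$ residue classes modulo each prime $p$. Then $\cS$ is covered by $O(B^{r\theta+\epsilon})$ irreducible varieties $Y$, each defined over $\QQ$ and meeting $\cS$, such that
\begin{enumerate}
\item $\deg Y\leq\theta^{-\dim Y}$; and
\item every polynomial of degree at most $D_0$ that vanishes on $\cS$ vanishes on $Y$.
\end{enumerate}
The implied constant depends only on the fixed parameters.
\end{proposition}
\begin{proof}
We may assume that $B$ is large. Fix an integer $k\geq rN/\epsilon$. Take a set $\Omega$ of primes in $[B^{\theta/k},2B^{\theta/k}]$, whose size is a constant to be chosen later. We consider subsets $A\subset\Omega$ with $\#A\leq k+N+1$, and write $q_A$ for the product of the primes in $A$. With $D$ as in Lemma~\ref{lemma:det}, put $D_Y=\max\{D,D_0,\deg Y\}$.

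For $\mathbf a\in\cS$, let $\cF(\mathbf a,A)$ be the smallest family of irreducible varieties that contains $\Aff^N$ and, together with members $Y$ and $Y'$, contains the irreducible components of
\begin{itemize}
\item the intersection $Y\cap Y'$;
\item the singular locus of $Y$;
\item for each $A'\subset A$, the common zero set in $Y$ of all polynomials of degree at most $D_Y$ vanishing on $\{\mathbf x\in\cS\cap Y:\mathbf x\equiv\mathbf a\bmod q_{A'}\}$.
\end{itemize}
Every member other than $\Aff^N$ arises by one operation from members of strictly larger dimension. By B\'ezout's theorem and descending induction on dimension, the number and degrees of the members are bounded in terms of $N,D,D_0,k$. These bounds do not depend on $\#\Omega$.

The family depends on $\mathbf a$ only modulo $q_A$. So the families with $\#A\leq k+N$ have altogether
\begin{equation}\label{eq:members}
\ll B^{r\theta(k+N)/k}\leq B^{r\theta+\epsilon}
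\end{equation}
members. It remains to find one that contains $\mathbf a$ and has the required properties.

Let $Y=Y(\mathbf a,A)$ be a member of $\cF(\mathbf a,A)$ through $\mathbf a$ of least dimension. By the first operation it is contained in every member through $\mathbf a$. Hence it is unique, and
\begin{equation}\label{eq:monotone}
Y(\mathbf a,A)\subset Y(\mathbf a,A')\quad\text{ whenever }A'\subset A.
\end{equation}
By the second operation, $Y$ is smooth at $\mathbf a$. By the third,
\begin{equation}\label{eq:dense}
\begin{gathered}
\text{a polynomial of degree at most $D_Y$ that vanishes on}\\
\{\mathbf x\in\cS\cap Y:\mathbf x\equiv\mathbf a\bmod q_A\}\text{ vanishes on }Y.
\end{gathered}
\end{equation}
This gives (2). It also shows that the space $I$ of polynomials of degree at most $D_Y$ vanishing on $Y$ is defined by vanishing at the points of $\cS\cap Y$. By Cramer's rule, $I$ has a basis of integer polynomials with coefficients $B^{O(1)}$.

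The polynomials of degree at most $\deg Y$ vanishing on $Y$ cut out $Y$, and their differentials span the conormal space at every smooth point. Indeed, the equations of general linear projections of $Y$ onto hypersurfaces already do so; see the proof of~\cite[Theorem~1]{Mumford}. Therefore $Y$ is defined over $\QQ$. Moreover, some $N-\dim Y$ elements of our basis have a non-zero maximal Jacobian minor $J$ at $\mathbf a$, and $|J|\leq B^C$ with $C$ independent of $\#\Omega$. At most $Ck/\theta$ primes of $\Omega$ divide $J$.

Now colour each $A$ by $\dim Y(\mathbf a,A)\in\{0,\dots,N\}$. If $\#\Omega$ is large enough, repeated use of Ramsey's theorem gives $\Omega'\subset\Omega$, with $\#\Omega'>k+N+1+Ck/\theta$, such that the colour of $A\subset\Omega'$ depends only on $\#A$ for $k\leq\#A\leq k+N+1$. By~\eqref{eq:monotone} this colour is non-increasing in $\#A$. So it is the same for two consecutive sizes $i$ and $i+1$, with $k\leq i\leq k+N$.

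If $A,A'\subset\Omega'$ have size $i$ and differ in one element, then~\eqref{eq:monotone} and irreducibility give
\[Y(\mathbf a,A)=Y(\mathbf a,A\cup A')=Y(\mathbf a,A').\]
Thus all subsets of $\Omega'$ of size $i$ give the same variety $Y$. Fix a minor $J$ for this $Y$, and choose such a subset $A$ with $q_A$ coprime to $J$. We have $q_A\geq B^\theta$. If (1) failed, Lemma~\ref{lemma:det} would contradict~\eqref{eq:dense}. So $Y$ satisfies (1), and it is among the varieties counted in~\eqref{eq:members}.
\end{proof}

We will always take $r=3$ and $\theta=0.63$. Since $\theta^3>\frac14$, each $Y$ of dimension at most $3$ is then a point, a line, a surface of degree at most $2$, or a threefold of degree at most $3$.

\section{Integral points on threefolds}
Theorem~\ref{theorem:paucity} will follow from a more general statement.

\begin{theorem}\label{theorem:threefold}
Let $\Phi\in\ZZ[x_1,\dots,x_4]$ have degree $n\geq3$ and non-singular leading form, and let $V\subset\Aff^4$ be its zero set. If $n=3$, assume that $V$ contains a plane defined over $\QQ$. Then $V$ contains finitely many planes, and the number of $\mathbf x\in V\cap\ZZ^4$ with $|\mathbf x|\leq B$ that lie on none of them is $O(B^{2-\delta})$.
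\end{theorem}

In this section a \emph{solution} is a point $\mathbf x\in V\cap\ZZ^4$ with $|\mathbf x|\leq B$. Let $\overline V\subset\PP^4$ be the closure of $V$, and let $S$ be its section at infinity, a smooth surface of degree $n$. Then $\overline V$ is irreducible and smooth along $S$, so it has finitely many singular points. The direction of a line in $V$ is a point of $S$.

We quote three results.
\begin{itemize}
\item The surface $S$ contains finitely many irreducible curves of degree at most $n-2$ (Colliot-Th\'el\`ene, appendix to~\cite{HB}).
\item The surface $S$ has $O(E^{2+\epsilon})$ rational points of height at most $E$~\cite[Theorem~9]{HB}.
\item An irreducible affine surface of degree $d$ has $O(B^{1+1/d+\epsilon})$ integral points of norm at most $B$~\cite{Pila}.
\end{itemize}

\subsection{Lines}
\begin{lemma}\label{lemma:lines}
There is a closed subset $Z\subsetneq V$ such that
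\begin{enumerate}
\item each point of $S$ is the direction of $O(1)$ lines of $V$ not contained in $Z$;
\item $Z$ contains every line of $V$ whose direction lies on a curve in $S$ of degree at most $n-2$; and
\item $Z$ contains every plane in $V$, and also every quadric surface in $V$ if $n\geq4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cL$ be an irreducible component of the variety of lines in $V$, and suppose that its lines sweep out a dense subset of $V$. Then $\dim\cL\geq2$. We claim that $\dim\cL=2$ and that the direction map $\cL\to S$ is generically finite.

If a general line of $\cL$ meets the singular locus, then all lines of $\cL$ pass through one point of $V$. The direction map is then injective, and the claim follows.

Otherwise the closure $\ell$ of a general line lies in the smooth locus of $\overline V$. Its normal bundle is $\mathcal N=\mathcal O(a)\oplus\mathcal O(b)$, with $a+b=3-n$ by adjunction. The tangent space $T_\ell\cL$ embeds in $H^0(\ell,\mathcal N)$. By generic smoothness of the map from the universal line to $\overline V$, these sections generate $\mathcal N$ at a general point. Hence $a,b\geq0$. This forces $n=3$ and $a=b=0$, so $T_\ell\cL=H^0(\ell,\mathcal N)$ has dimension $2$. As $\ell$ is transverse to $S$, the differential of the direction map is evaluation of sections at $\ell\cap S$. This is an isomorphism, which proves the claim.

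The positive-dimensional fibres of $\cL\to S$ therefore lie in a subvariety of dimension at most $1$. Put the lines of this subvariety into $Z$, for each $\cL$, together with the lines of all components that do not sweep out a dense set, and take the closure. This gives (1).

By (1), the remaining lines with direction on one of the finitely many curves in (2) form a family of dimension at most $1$. We add the closure of their union to $Z$. Finally, each surface in (3) is a union of lines of the kind in (2).
\end{proof}

These properties persist when $Z$ is enlarged. Each plane in $V$ is a component of $Z$, so there are finitely many. The other components of $Z$ contain $O(B^{3/2+\epsilon})$ solutions. Thus we only need to count solutions outside $Z$.

Let $1\leq K\leq B$ be a parameter. Call a line of $V$ \emph{rich} if it is not contained in $Z$ and contains more than $K$ solutions.

\begin{lemma}\label{lemma:rich}
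The rich lines contain $O(B^{2+\epsilon}/K)$ solutions in total.
\end{lemma}
\begin{proof}
A rich line has a primitive integral direction vector $\mathbf v$ with $|\mathbf v|\leq4B/K$, and it contains at most $4B/|\mathbf v|$ solutions. By Lemma~\ref{lemma:lines}(1), there are $O(E^{2+\epsilon})$ rich lines with $E\leq|\mathbf v|<2E$. These contribute $O(BE^{1+\epsilon})$ solutions. Sum over dyadic $E\leq4B/K$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:threefold} for $n\geq4$}
Let $\cS$ be the set of solutions outside $Z$ and outside the rich lines. It meets $O(p^3)$ classes modulo each prime $p$. Proposition~\ref{prop:cover}, with $D_0=n$, covers $\cS$ by $O(B^{1.89+\epsilon})$ varieties $Y\subset V$, none contained in $Z$. No $Y$ is a threefold, since $\deg V\geq4$. No $Y$ is a surface, by Lemma~\ref{lemma:lines}(3). So each is a point or a line that is not rich, and $\#\cS\ll KB^{1.89+\epsilon}$. Taking $K=B^{0.055}$ and using Lemma~\ref{lemma:rich}, we find $O(B^{1.945+\epsilon})$ solutions outside $Z$.\qed

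\section{Raising the degree}
Now let $n=3$. We keep the notation of the previous section.

\subsection{Conics}
For each plane $\Pi\subset V$ defined over $\QQ$, choose integer polynomials $\ell_1,\ell_2$ of degree $1$ that define it. After multiplying $\Phi$ by a positive integer, we can write
\begin{equation}\label{eq:plane}
\Phi=\ell_1q_1+\ell_2q_2,
\end{equation}
with integer polynomials $q_1,q_2$ of degree at most $2$. Let $\bar q_i$ be the binary quadratic form obtained by restricting the quadratic part of $q_i$ to the directions of $\Pi$. A common projective zero of $\bar q_1$ and $\bar q_2$ would be a singular point of $S$, so there is none.

It follows that the discriminant $\Delta(h,k)$ of $h\bar q_1+k\bar q_2$ is not identically zero. Otherwise $\bar q_1$ and $\bar q_2$ would be squares of independent linear forms, and their sum would be non-degenerate. For each $\Pi$, we enlarge $Z$ by the set of points of $V$ where $\Delta(\ell_1,\ell_2)=0$, which lies in two hyperplanes.

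\begin{lemma}\label{lemma:conic}
For each $\Pi$ and each $(h,k)\in\ZZ^2$, there are $O(B^\epsilon)$ solutions outside $Z$ with $(\ell_1,\ell_2)=(h,k)$.
\end{lemma}
\begin{proof}
We may assume that $h,k\ll B$ and $\Delta(h,k)\neq0$. Two of the $x_i$ serve as coordinates on the plane $(\ell_1,\ell_2)=(h,k)$. This plane meets $V$ in the conic $hq_1+kq_2=0$, whose quadratic part is non-degenerate.

If the conic is singular, it consists of lines parallel to $\Pi$. These lie in $Z$ by Lemma~\ref{lemma:lines}(2). Otherwise, completing the square maps the solutions injectively to integer solutions of an equation $s^2-dt^2=m$, where $dm\neq0$ and $d,m,s,t\ll B^{O(1)}$. Such an equation has $O(B^\epsilon)$ solutions, by the divisor bound and the fact that a quadratic field has $O(\log B)$ units of height $B^{O(1)}$.
\end{proof}

\subsection{A fifth coordinate}
Fix one rational plane $\Pi_0\subset V$, with its identity~\eqref{eq:plane}. Let $\mathbf x\notin\Pi_0$ be a solution, and put $g=\gcd(\ell_1(\mathbf x),\ell_2(\mathbf x))$. Since $\ell_1(\mathbf x)/g$ and $\ell_2(\mathbf x)/g$ are coprime, there is a unique integer $z$ with
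\begin{equation}\label{eq:lift}
gq_1(\mathbf x)=z\ell_2(\mathbf x),\qquad gq_2(\mathbf x)=-z\ell_1(\mathbf x).
\end{equation}
It satisfies
\begin{equation}\label{eq:zsize}
|z|\ll\frac{gB^2}{\max\{|\ell_1(\mathbf x)|,|\ell_2(\mathbf x)|\}}.
\end{equation}
Divisibilities of this kind enter Hooley's sieve approach to sums of two powers as congruence conditions; see~\cite{Br15}. We keep the quotient $z$ as a new coordinate. Geometrically, this reverses the classical projection of an intersection of two quadrics from one of its points.

\begin{lemma}\label{lemma:degree}
Let $g\neq0$. The closure $V_g\subset\Aff^5$ of the set of $(\mathbf x,z)$ satisfying~\eqref{eq:lift} with $\mathbf x\in V\setminus\Pi_0$ is an irreducible threefold of degree at least $4$.
\end{lemma}
\begin{proof}
The set is the graph of a regular function on $V\setminus\Pi_0$, so it is an irreducible threefold. Forgetting $z$ is projection from the point $o$ at infinity on the $z$-axis, and it maps $V_g$ birationally to $V$. Hence $\deg V_g$ is $3$ plus the multiplicity of $o$ on the projective closure of $V_g$.

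Choose a point of $\Pi_0$ at which $q_1$ and $q_2$ do not both vanish, and approach it from $V\setminus\Pi_0$. Then $\mathbf x$ stays bounded while $|z|\to\infty$. So $o$ lies on the projective closure.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:threefold} for $n=3$}
From the solutions outside $Z$, discard those on rich lines, and those for which some rational plane $\Pi\subset V$ has
\begin{equation}\label{eq:discard}
\gcd(\ell_1,\ell_2)>K\quad\text{ or }\quad\max\{|\ell_1|,|\ell_2|\}\leq BK^{-\frac12}.
\end{equation}
For each $\Pi$, there are $O(B^2/K)$ possible values of $(\ell_1,\ell_2)$ in~\eqref{eq:discard}. By Lemma~\ref{lemma:rich} and Lemma~\ref{lemma:conic}, we have discarded $O(B^{2+\epsilon}/K)$ solutions.

Sort the remaining solutions by the value $g\leq K$ attached to $\Pi_0$, and let $\cS_g\subset\ZZ^5$ be the set of their lifts $(\mathbf x,z)$. By~\eqref{eq:zsize}, these have norm $O(K^{3/2}B)$.

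We check that $\cS_g$ meets $O(p^3)$ classes modulo each prime $p$, uniformly in $g$. There are $O(p^3)$ classes for $\mathbf x$. By~\eqref{eq:lift}, the class of $\mathbf x$ determines that of $z$, except in the $O(p^2)$ classes where $p$ divides both $\ell_1$ and $\ell_2$. Each of those allows at most $p$ classes for $z$.

Proposition~\ref{prop:cover}, with $D_0=3$, now covers $\cS_g$ by $O((K^{3/2}B)^{1.89+\epsilon})$ varieties $Y$, on which $\Phi=0$ and~\eqref{eq:lift} hold. Let $T\subset V$ be the closure of the projection of such a $Y$. It is defined over $\QQ$ and is not contained in $Z$. The projection is injective away from $\Pi_0$, so $\dim T=\dim Y$. Also $\deg T\leq\deg Y$. We claim that $Y$ contains $O(KB^\epsilon)$ points of $\cS_g$.

If $\dim Y=3$, then $Y=V_g$, which is excluded by Lemma~\ref{lemma:degree}. If $\dim Y\leq1$, then $T$ is a point or a line that is not rich, and the claim holds.

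If $\dim Y=2$, then $T$ is an irreducible quadric, because all planes of $V$ lie in $Z$. It spans a rational hyperplane, which meets $V$ in $T$ and a rational plane $\Pi$. In terms of the polynomials $\ell_1,\ell_2$ belonging to this $\Pi$, the hyperplane is $a\ell_1=b\ell_2$ for some coprime integers $a,b$. So the remaining solutions on $T$ have $(\ell_1,\ell_2)=(tb,ta)$ for an integer $t$, and $|t|\leq K$ by~\eqref{eq:discard}. The claim follows from Lemma~\ref{lemma:conic}.

Summing over $g$, the number of solutions outside $Z$ is
\[\ll B^\epsilon\left(B^2K^{-1}+K^2(K^{\frac32}B)^{1.89}\right)=B^\epsilon\left(B^2K^{-1}+K^{4.835}B^{1.89}\right).\]
For $K=B^{1/54}$ this is $O(B^{2-1/54+\epsilon})$, which is $O(B^{2-1/55})$ when $\epsilon$ is small.\qed

\section{Counting values}
\subsection{Proof of Theorem~\ref{theorem:paucity}}
Take $\Phi(P,Q)=f(P)-f(Q)$. Its leading form $F(P)-F(Q)$ is non-singular because $F$ has non-zero discriminant, and $V$ contains the rational plane $P=Q$. By Theorem~\ref{theorem:threefold}, it remains to consider the finitely many planes of $V$. A plane not defined over $\QQ$ has all its rational points on a line, so it contributes $O(B)$.

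Suppose that a rational plane projects isomorphically to one of the two factors. Then it is the graph of a rational affine map $\gamma$ with $f\circ\gamma=f$. The linear part of $\gamma$ preserves $F$, so it is invertible and $\gamma\in G$. Hence $Q\in G\cdot P$ on this plane.

Any other plane is a product of two lines. Then $f$ is constant on each of them, so they are asymptotes. In both cases the pairs $(P,Q)$ are excluded from the count.\qed

\subsection{Proof of Theorem~\ref{theorem:values}}
Let $\cP$ be the set of non-exceptional $P$ with $|f(P)|\leq X$. By Lemma~\ref{lemma:height}, we have $R_f(X)=\#f(\cP)+O(1)$. Take $X$ large, and put
\[B=X^{\frac1{n-\delta}},\qquad E=X^\epsilon B^{2-\delta}=X^{1+\epsilon}B^{2-n}.\]
Let $\cP_B$ be the set of $P\in\cP$ with $|P|\leq B$. For $P\in\cP_B$, let $r(P)$ be the number of $Q\in\cP_B$ with $f(Q)=f(P)$. Lemma~\ref{lemma:tail} gives $\#(\cP\setminus\cP_B)\ll E$, so
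\[R_f(X)=\#f(\cP_B)+O(E)=\sum_{P\in\cP_B}\frac1{r(P)}+O(E).\]

Choose a constant $0<c<1$ such that $|P|\leq cB$ implies $|\gamma P|\leq B$ for all $\gamma\in G$. The group $G$ permutes the asymptotes, so every integral point in the orbit of a point of $\cP$ is again in $\cP$. Therefore $r(P)=\mu(P)$, unless
\begin{enumerate}
\item $|P|>cB$;
\item $P$ is fixed by a non-identity element of $G$; or
\item $f(P)=f(Q)$ for some $Q\in\cP_B$ outside $G\cdot P$.
\end{enumerate}
The first case holds for $O(E)$ points by Lemma~\ref{lemma:tail}, the second for $O(B)$ points, and the third for $O(E)$ points by Theorem~\ref{theorem:paucity}. Hence
\[R_f(X)=\sum_{P\in\cP}\frac1{\mu(P)}+O(E).\]
The function $\mu$ is periodic modulo $M$. Apply Theorem~\ref{theorem:points} to each class modulo $M$ and use~\eqref{eq:W}. Since $\frac1{n-1}<\frac{2-\delta}{n-\delta}$, the sum is $W_fA_FX^{2/n}+O(E)$.\qed

\subsection{Proof of Corollary~\ref{cor:all}}
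We must show that $O(E)$ integers are counted by both $R_f(X)$ and $L_f(X)$. An asymptote contributes $O(1)$ values unless its integral points form a progression $P_0+t\mathbf v$, $t\in\ZZ$, on which $p(t)=f(P_0+t\mathbf v)$ is non-constant. In that case $\deg p\geq2$ by assumption.

The equation $p(t)=f(x,y)$ has no root $t\in\QQ(x,y)$. Such a root would be integral over $\QQ[x,y]$, hence a polynomial, and then $F$ would have a repeated factor. So the points $P$ for which $p(t)=f(P)$ has a rational root form a thin subset of $\Aff^2(\QQ)$. By Cohen's theorem~\cite{Cohen}, a thin subset has $O(B^{3/2}\log B)$ integral points of norm at most $B$. Adding the $O(E)$ points of $\cP\setminus\cP_B$ and the finitely many values that are represented infinitely often gives the required bound.\qed

\end{document}
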